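\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\M}{\mathbf M}
\newcommand{\Mt}{\widetilde{\mathbf M}}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\Y}{\mathcal Y}
\newcommand{\A}{\mathbf A}
\newcommand{\C}{\mathbf C}
\newcommand{\B}{\mathbb B}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}

\title[Naked singularities for the EMB system]{Naked singularities for the Einstein-Maxwell-Boltzmann system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{83C75; 35Q20; 76Y05}
\keywords{Naked singularity; Einstein-Boltzmann system; hydrodynamic limit; implosion}

\begin{document}

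\begin{abstract}
Consider a relativistic gas of massive particles, charged or neutral, which collide as hard balls and move in their own gravitational and electromagnetic fields. For every value of the mean free path, we construct smooth, spherically symmetric, asymptotically flat Cauchy data of arbitrarily small mass for which the curvature blows up in finite proper time, no trapped sphere forms, and future null infinity is incomplete. Thus naked singularities occur for kinetic matter. Near the singular point the effective Knudsen number tends to zero, and the gas follows a self-similar implosion of the Euler equations. The proof combines $H^k$ estimates uniform in the Knudsen number with the monotonicity of the Hawking mass.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Einstein-Maxwell-Boltzmann system}
A dilute relativistic gas or plasma is described by the Boltzmann equation, coupled with the fields that the particles generate. Fluid equations arise from it when the mean free path is small. For the relativistic Vlasov-Maxwell-Boltzmann system with hard ball collisions, Guo and Xiao \cite{GX} justified this approximation around small global solutions of the Euler-Maxwell system. Large fluid solutions can become singular, and one would like to know whether such singularities disappear at a positive mean free path.

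The question is sharpest in general relativity. Dust and perfect fluids can form naked singularities, that is, singularities which are not hidden inside a black hole \cite{Ch84,GHJ}. These examples are often blamed on the matter model, and kinetic matter is the usual remedy proposed. In this paper we show that the hard ball gas also forms naked singularities, at any fixed mean free path. To our knowledge these are the first examples arising from smooth data for a kinetic matter model.

The Einstein-Maxwell-Boltzmann system consists of the Boltzmann equation for particles of charge $e_0\in\R$, the Maxwell equations with their current as source, and the Einstein equations with the stress tensors of the particles and of the field as source. The rest mass, the speed of light and Newton's constant are set to one. In spherical symmetry we write the metric as
\[
-e^{2\mu}dt^2+e^{2\lambda}dr^2+r^2d\omega^2,\qquad r=|x|,\quad x\in\R^3 .
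\]
Let $p\in\R^3$ be the momentum in an orthonormal frame, $p^0=\sqrt{1+|p|^2}$, $\hat p=p/p^0$ and $p_r=p\cdot x/r$. The distribution function $F(t,x,p)\ge0$ is called symmetric if it is invariant under simultaneous orthogonal transformations of $x$ and $p$. It then satisfies (see \cite{RR} for the coordinates)
\begin{equation}\label{kin}
\partial_tF+e^{\mu-\lambda}\hat p\cdot\nabla_xF-\big(\partial_t\lambda\,p_r+e^{\mu-\lambda}\partial_r\mu\,p^0-e_0e^\mu E\big)\frac xr\cdot\nabla_pF=\frac{e^\mu}{\varepsilon}Q(F,F),
\end{equation}
which is coupled with
\begin{equation}\label{field}
\begin{aligned}
&e^{-2\lambda}=1-\frac{2m}r,\qquad \partial_rm=4\pi r^2\varrho+\frac{r^2E^2}2,\qquad \partial_r(r^2E)=4\pi e_0r^2e^\lambda n,\\
&\partial_r\mu=e^{2\lambda}\Big(\frac m{r^2}+4\pi rP-\frac{rE^2}2\Big),\qquad \partial_t\lambda=-4\pi re^{\mu+\lambda}j .
\end{aligned}
\end{equation}
Here $\varepsilon>0$ is the Knudsen number, $E$ is the radial electric field, $m$ is the Hawking mass, and $(n,\varrho,j,P)=\int(1,p^0,p_r,p_r^2/p^0)F\,dp$. We take $m=\mu=E=0$ at $r=0$, so that $t$ is the proper time at the center. The case $e_0=0$ is the Einstein-Boltzmann system.

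{\it Hypothesis on the collision kernel.} As in \cite{GX}, the differential cross section is constant:
\begin{equation}\label{Q}
Q(F,G)=\frac1{p^0}\int\frac{dq}{q^0}\frac{dp'}{p'^0}\frac{dq'}{q'^0}\,\mathsf s\,\delta^{(4)}(p+q-p'-q')\big[F(p')G(q')-F(p)G(q)\big],
\end{equation}
where $\mathsf s=(p^0+q^0)^2-|p+q|^2$. We write $Q=Q^+-Q^-$ and $Q^-(F,G)=F\nu[G]$. The gain term $Q^+$ is symmetric in $F$ and $G$.

\subsection{Self-similar variables}
For massless particles, the local Maxwellian $\exp(u^\alpha p_\alpha/T)$ has particle current $8\pi T^3u^\alpha$ and stress tensor $8\pi T^4(4u^\alpha u^\beta+\eta^{\alpha\beta})$, where $\eta$ is the Minkowski metric. We call their conservation laws in Minkowski space the massless Euler system. For $t<0$ put
\[
\tau=-t=e^{-s},\qquad y=x/\tau,\qquad Z=|y|.
\]
The following profile is constructed in Appendix 2.

\begin{proposition}\label{profile}
There are $\beta\in(\frac13,1-\frac1{\sqrt3})$ and analytic functions $V$ (odd) and $\Theta$ (even) on $\R$, with $|V|<1$, $\Theta>0$ and $V'(0)=\beta$, such that the three-velocity $\mathbf u=-V(Z)y/Z$ and the temperature $T=\tau^{-\beta}\Theta(Z)$ solve the massless Euler system. Moreover, there is a smooth function $\varphi>0$ on $[0,3]$, constant near $0$, such that
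\begin{equation}\label{repel}
\Big(\frac{\ell_\sigma}{\varphi}\Big)'>0\ \text{ on }[0,3],\qquad\text{where}\quad \ell_\sigma=Z+\frac{\sigma-V}{1-\sigma V},\quad\sigma\in\Big\{0,\pm\frac1{\sqrt3}\Big\}.
\end{equation}
\end{proposition}

Write $F(t,x,p)=\F(s,y,\tau^\beta p)$. In what follows $p$ usually denotes the rescaled momentum. The rest mass becomes $\m=\tau^\beta$, so $p^0=\sqrt{\m^2+|p|^2}$, and $Q$ is given by \eqref{Q} with this $p^0$. Put
\[
\alpha=3\beta-1,\quad \kappa=\varepsilon\tau^\alpha,\quad \gamma_1=\tau^{2-4\beta},\quad\gamma_2=e_0^2\tau^{2-2\beta},\quad c=e^{\mu-\lambda},\quad K_i=p^0\partial_{p_i}.
\]
For a radial function $a(y)$, let $\mathcal Ga$ be the regular radial vector field with divergence $4\pi a$. Let $(\bar n,\bar\varrho,J,\mathsf P)=\int(1,p^0,p,p\otimes\hat p)\F\,dp$. The first four equations in \eqref{field} become
\begin{equation}\label{fields}
\begin{aligned}
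&\bar E=\mathcal G(e^\lambda\bar n),\qquad \bar G=\mathcal G\Big(\bar\varrho+\frac{\gamma_2}{8\pi}|\bar E|^2\Big),\qquad e^{-2\lambda}=1-2\gamma_1\,y\cdot\bar G,\\
&\nabla_y\mu=\gamma_1e^{2\lambda}\Big(\bar G+4\pi\mathsf Py-\frac{\gamma_2}2|\bar E|^2y\Big),\qquad\mu(s,0)=0 .
\end{aligned}
\end{equation}
Substituting the last equation of \eqref{field} in \eqref{kin}, we get
\begin{gather}
\D\F+\Y\F=\frac{e^\mu}\kappa Q(\F,\F),\qquad \D=\partial_s+(y+c\hat p)\cdot\nabla_y-\beta p\cdot\nabla_p,\label{main}\\
\Y=\Big\{4\pi\gamma_1e^{\mu+\lambda}(J\cdot\hat p)y-c\nabla_y\mu+\frac{\gamma_2e^\mu}{p^0}\bar E\Big\}\cdot K.\notag
\end{gather}
Since $\beta>\frac13$, the effective Knudsen number $\kappa$ tends to zero as $s\to\infty$. Since $\beta<1-\frac1{\sqrt3}<\frac37$, for large $s$ we have
\begin{equation}\label{small}
\m+\gamma_1+\gamma_2/\m\le\kappa .
\end{equation}

Let $(\bar p^0,\bar p)$ be the image of $(p^0,p)/\Theta$ under the pure boost to the rest frame of $\mathbf u(y)$. We define
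\[
\M=e^{-\bar p^0},\qquad \chi=\Big(\frac{4-\bar p^0}2,\frac{\bar p^0}{\sqrt{12}},\frac{\bar p}2\Big),\qquad W=(1+p^0)^{-N},\qquad \Mt=\M+\kappa^2W,
\]
where $N\geq 10$ is fixed in Lemma \ref{coll}. Then $Q(\M,\M)=0$. For each $y$, the five components of $\chi$ span the same space as the collision invariants $\psi=(1,p^0,p)$. We decompose
\begin{equation}\label{dec}
\F=\M+f,\qquad f=\Mt\chi\cdot w+h,\qquad\int\psi h\,dp=0 ,
\end{equation}
and put $Lf=Q(\M,f)+Q(f,\M)$. If $\F$ is symmetric, then $w(s,y)\in\R^5$ consists of two radial functions and a radial vector field. We call such a $w$ symmetric too.

\subsection{Notations}
Let $\B=\{|y|\le3\}$, with outer normal $\mathbf n$, and let $H^j=H^j(\B)$. For ordered tuples $I,J$ we write $\partial_I$ and $K_J$ for the corresponding products of the $\partial_{y_i}$ and of the $K_i$. Define
\[
|f|_*^2=\int_{\R^3}\frac{f^2}{\Mt}\,dp,\qquad\|f\|_j^2=\sum_{|I|+|J|\le j}\int_\B|\partial_IK_Jf|_*^2\,dy,\qquad\Lambda=|\log\kappa| .
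\]
The space $X^j$ is defined in the same way with $W$ in place of $\Mt$, so that $\|f\|_{X^j}\lesssim\|f\|_j\lesssim\kappa^{-1}\|f\|_{X^j}$. A distribution function is called smooth if it lies in every $X^j$. The constants in $\lesssim$ may depend on $\varepsilon$, $e_0$, the profile and the order of the norm, but not on $s$ or on the initial time $s_0$.

\subsection{Main results}
A {\it development} of data on $\Sigma\simeq\R^3$ is a smooth spherically symmetric solution of the Einstein-Maxwell-Boltzmann system which has $\Sigma$ as its past boundary and as a Cauchy hypersurface. It need not be covered by the coordinates $(t,r)$.

\begin{theorem}\label{result}
Let $\varepsilon>0$, $e_0\in\R$ and $\delta>0$. There are $\tau_0\in(0,\delta)$, smooth, complete, spherically symmetric data on $\Sigma=\{t=-\tau_0\}$, and a development $\mathcal M_0$ of these data with the following properties.

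{\rm(i)} Initially $0\le F\le2$, and $F$ decays exponentially in $p$ and vanishes for $r\ge4\tau_0$. The ADM mass is at most $\delta$. Outside the outgoing light cone from $r=4\tau_0$, $\mathcal M_0$ is the corresponding region of a Reissner-Nordstr\"om spacetime (Schwarzschild if $e_0=0$).

{\rm(ii)} $\mathcal M_0$ contains the cone $\mathcal C=\{-\tau_0\le t<0,\ r\le2|t|\}$. Uniformly in $\mathcal C$, as $t\to0$,
\begin{equation}\label{blow}
|t|^{3\beta}n=\frac{8\pi\Theta^3}{\sqrt{1-V^2}}+o(1),\qquad |t|^{8\beta}R_{ab}R^{ab}=3\cdot2^{14}\pi^4\Theta^8+o(1),
\end{equation}
where $R_{ab}$ is the Ricci tensor and $V,\Theta$ are evaluated at $r/|t|$.

{\rm(iii)} Let $\mathcal M$ be any development containing $\mathcal M_0$, for instance an inextendible one. Then $2m/r\le\min\{\delta,\frac12\}$ on $\mathcal M$, so $\mathcal M$ contains no trapped sphere. Let $\mathcal H$ be the outgoing light cone from the sphere $r=5\tau_0$ of $\Sigma$. Then $\mathcal H$ extends to $r=\infty$, and every future directed ingoing radial null geodesic starting on $\mathcal H$ with $\dot r=-1$ has affine length at most $10\tau_0$ in $\mathcal M$.
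\end{theorem}

Part (iii) says that future null infinity is incomplete in the sense of Christodoulou \cite{Ch99}. This is the usual definition of a naked singularity \cite{RSR}.

\begin{remark}
The data may be perturbed. After any sufficiently small symmetric perturbation, finitely many parameters can be adjusted so that the singularity still forms; see Proposition \ref{global}. We do not claim that it forms for an open set of data. The theorem is therefore consistent with weak cosmic censorship for generic data, and shows that the word ``generic'' cannot be dropped for this model.
\end{remark}

\begin{remark}
Gravity is weak near the vertex of $\mathcal C$, where $2m/r=O(|t|^{2-4\beta})$. The singularity is produced by the matter, and gravity fails to hide it. We do not determine the whole future boundary of $\mathcal M$, and we do not exclude further singularities outside $\mathcal C$. Part (iii) holds in either case.
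\end{remark}

We now explain the proof. Equation \eqref{main} is a hydrodynamic limit problem on an infinite time interval, in which the Knudsen number, the rest mass and the fields tend to zero together.

Section \ref{sloc} contains the properties of $Q$ and the local theory. The collision frequency is bounded, while the derivatives of $\log\M$ and the gravitational force grow linearly in $p$. So the weight $\M^{-1}$ cannot be used. The weight $\Mt^{-1}$ keeps the coercivity of $L$ and costs only powers of $\Lambda$. It encodes in a single norm the splitting of Caflisch \cite{Ca}, with polynomial tails as in \cite{GMM}. Momentum regularity is measured with the boosts $K_i$, which obey a Leibniz rule with $Q$.

In Section \ref{seuler} we use \eqref{repel} to show that the linearized Euler semigroup decays, up to a finite dimensional subspace. In Section \ref{shk} we prove the $H^k$ estimate for the remainder. By itself it gives only $f=O(\kappa^{1/2})$, which is borderline for the term $\kappa^{-1}Q(f,f)$. The semigroup improves this to $w=O(\kappa^{3/4})$ with one derivative less, and that suffices. No Hilbert expansion is needed. Section \ref{scone} removes the unstable directions by Brouwer's theorem.

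In Section \ref{smain} we leave the cone. The Hawking mass decreases along ingoing light rays, and on the boundary of $\mathcal C$ it is $O(r^{3-4\beta})$ with $3-4\beta>1$. This prevents trapping in every development and bounds the length of the ingoing rays.

We briefly review related works. Naked singularities were constructed for dust and for scalar fields by Christodoulou \cite{Ch84,Ch94}, and in vacuum by Rodnianski and Shlapentokh-Rothman \cite{RSR}. For perfect fluids with small sound speed they were constructed by Guo, Had\v zi\'c and Jang \cite{GHJ}, following Ori and Piran. For collisionless matter, small data give complete spacetimes \cite{RR}, and first singularities in the untrapped region can occur only at the center \cite{DR}. The singular Einstein-Vlasov solutions of \cite{RV} have distribution functions which are measures.

The idea of lifting a smooth Euler implosion to a kinetic equation is due to Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCG}. They obtained blow-up for the classical Landau equation with very hard potentials, and the classical Boltzmann equation with very hard potentials was treated in \cite{JSW,NC}. These potentials lie outside the physical range; see \cite{GHS}. Smooth implosions and the scheme for their finite codimension stability come from Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}. Weights of the form $\varphi^{2k}$ were used in \cite{CCSV}. Relativistic implosions were constructed by Shao, Wei and Zhang \cite{SWZ}, who take the ratio of the eigenvalues at the sonic point in $(3,4)$. In our notation this gives $\beta<\frac14$, whereas we need $\beta>\frac13$, which is the reason for Appendix 2. For the massless hard ball gas near equilibrium, see \cite{STV}.

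\section{Collision operator and local solutions}\label{sloc}

The following lemma is proved in Appendix 1.

\begin{lemma}\label{coll}
If $N$ is large enough, there is $c_0>0$ such that for $|y|\le5$ and all large $s$,
\begin{gather}
|Q^\pm(f,g)|_*\lesssim|f|_*|g|_*,\label{bil}\\
\int\frac{f\,Lf}{\Mt}\,dp\le-c_0|f|_*^2+C\Big|\int\psi f\,dp\Big|^2.\label{coer}
\end{gather}
The estimate \eqref{bil} also holds with $W$ in place of $\Mt$.
\end{lemma}

We record some elementary facts. The $K_i$ generate the Lorentz boosts, and $p^0Q^\pm$ is Lorentz invariant. Hence
\begin{equation}\label{leib}
K_iQ^\pm(f,g)=Q^\pm(K_if,g)+Q^\pm(f,K_ig)-\hat p_iQ^\pm(f,g).
\end{equation}
We denote by $\varpi$ any polynomial in $\hat p$ and $\m/p^0$. Such functions are bounded, and their class is preserved by $K_i$. Also $[K_i,K_j]=\hat p_iK_j-\hat p_jK_i$. The operator $\partial_s-\beta p\cdot\nabla_p$ commutes with $K_i$, and multiplies $p^0$ and $p$ by $-\beta$. Therefore $[\partial_IK_J,\D+\Y]$ is a combination of operators $\varpi\,\partial_{I'}K_{J'}$ with $|I'|+|J'|\le|I|+|J|$.

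By considering $p^0\le C\Lambda$ and $p^0\ge C\Lambda$ separately, we see that $(p^0)^j\M\lesssim\Lambda^j\Mt$. Thus, when $c$ is bounded,
\begin{equation}\label{logs}
|\D\Mt|+|K\Mt|\lesssim\Lambda\Mt,\qquad\sup_{y\in\B}|f|_*\lesssim\Lambda^2\|f\|_2 .
\end{equation}
The second bound is the Sobolev inequality for $f\Mt^{-1/2}$. Finally, $\int(1+p^0)|f|\,dp\lesssim|f|_*$.

\begin{lemma}\label{local}
Let $k\ge6$ and $A\ge1$. There is $s_*$ such that the following holds on $\B$, and also on the ball $\{|y|\le5\}$.

{\rm(a)} If $s\ge s_*$, $\F$ is symmetric and $\|\F\|_{X^k}\le2A$, then \eqref{fields} has a unique small solution $\lambda$. The operator $\Y$ is a finite sum of terms $a(y)\varpi K_i$, and
\begin{equation}\label{coef}
\|\lambda\|_{H^k}+\|\mu\|_{H^k}\lesssim\gamma_1,\qquad\|a\|_{H^k}\lesssim\kappa .
\end{equation}

{\rm(b)} Smooth symmetric data $\F(s_1)\ge0$ with $s_1\ge s_*$ and $\|\F(s_1)\|_{X^k}\le A$ generate a unique smooth solution of \eqref{fields}--\eqref{main}, without boundary conditions. It exists for a time depending only on $A$ and an upper bound for $s_1$. It is symmetric and nonnegative. On sets of data bounded in $X^{k+1}$, it depends continuously on the data in $X^k$. It solves the full Einstein-Maxwell-Boltzmann system.
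\end{lemma}

\begin{proof}
By elliptic regularity and Newton's theorem, $\mathcal G$ maps $H^j$ to $H^{j+1}$. The moments of $\F$ are $O(A)$ in the algebra $H^k$. So for small $\gamma_1$ the first line of \eqref{fields} is solved by a contraction for $\lambda$, and the second line gives $\mu$. Together with \eqref{small} this proves (a). The fields are Lipschitz functions of the moments, and inherit their higher regularity.

For (b) we iterate
\[
\big(\D^l+\Y^l+\kappa^{-1}e^{\mu^l}\nu[\F^l]\big)\F^{l+1}=\kappa^{-1}e^{\mu^l}Q^+(\F^l,\F^l),
\]
with coefficients computed from $\F^l$. On the boundary $(y+c\hat p)\cdot\mathbf n>0$. So backward characteristics stay in the ball, each iterate is nonnegative, and the boundary terms in the energy estimates have a good sign. By \eqref{bil}, \eqref{leib}, \eqref{coef} and $|KW|\lesssim W$, the iterates are bounded by $2A$ in $X^k$ and contract in $X^{k-1}$ on a short interval. For $j>k$, the $X^j$ estimate is linear in the $X^j$ norm, with a coefficient depending on the $X^{j-1}$ norm. This gives smoothness on the same interval. The estimate for differences gives uniqueness and continuous dependence.

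It remains to check the last equation of \eqref{field}. We use the original variables. Put $\tilde\lambda=-4\pi re^{\mu+\lambda}j$ and $i=\int p_r F/p^0\,dp$. Taking moments and using $\partial_r(\lambda+\mu)=4\pi re^{2\lambda}(\varrho+P)$, we find
\[
\partial_t(e^\lambda n)+r^{-2}\partial_r(r^2e^\mu i)=(\partial_t\lambda-\tilde\lambda)e^\lambda n,\qquad\partial_t\varrho+r^{-2}\partial_r(r^2cj)=e_0e^\mu Ei .
\]
Let $D_1=r^2(\partial_tE+4\pi e_0e^\mu i)$ and $D_2=\partial_tm+4\pi r^2cj$. Then $\partial_t\lambda-\tilde\lambda=e^{2\lambda}D_2/r$, and
\[
\partial_rD_1=4\pi e_0re^{3\lambda}nD_2,\qquad\partial_rD_2=ED_1 .
\]
Both vanish at $r=0$, hence everywhere. This gives $\partial_t\lambda=\tilde\lambda$ and Amp\`ere's law. The total stress tensor is then divergence free, and the remaining angular Einstein equation follows from the Bianchi identity.
\end{proof}

We fix $A$ so large that $\|\F\|_{X^k}\le A$ whenever $\|w\|_{H^k}+\|h\|_k\le1$.

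\section{Estimates for the linearized Euler system}\label{seuler}

Define the $5\times5$ matrices
\begin{gather*}
\A^0=\int\chi\otimes\chi\,\Mt\,dp,\qquad\A^i=\int\hat p_i\,\chi\otimes\chi\,\Mt\,dp,\\
\C^i=y_i+c(\A^0)^{-1}\A^i,\qquad\C^0=(\A^0)^{-1}\int\chi\otimes\D(\Mt\chi)\,dp .
\end{gather*}
The condition in \eqref{dec} is preserved by $y$-derivatives and by $\partial_s-\beta p\cdot\nabla_p$. Hence integrating \eqref{main} against $\chi$ gives
\begin{equation}\label{weq}
\partial_sw+\C^i\partial_iw+\C^0w+c(\A^0)^{-1}\int\chi\,\hat p\cdot\nabla_yh\,dp=\mathsf r,
\end{equation}
where $\mathsf r=-(\A^0)^{-1}\int\chi(\D\M+\Y\F)\,dp$.

A subscript $\infty$ denotes the value of a matrix for $\m=\kappa=0$ and $c=1$. It is smooth in $y$ and independent of $s$. For these values $\int\chi\D\M\,dp=0$, by Proposition \ref{profile}. Note that $|p^0-|p||\le\m$ and $|\hat p-p/|p||\le\m/|p|$. We integrate by parts in $p$ in the term $\Y\F$, and use \eqref{small} and \eqref{coef}. Whenever $\|w\|_{H^k}+\|h\|_k\le1$, this gives
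\begin{equation}\label{pert}
\|\A^0-\A^0_\infty\|_{H^k}+\|\partial_s\A^0\|_{L^\infty}+\sum_{i=0}^3\|\C^i-\C^i_\infty\|_{H^k}+\|\mathsf r\|_{H^k}\lesssim\kappa .
\end{equation}
Thus, with $\mathcal A=-\C^i_\infty\partial_i-\C^0_\infty$,
\begin{equation}\label{duh}
\partial_sw=\mathcal Aw+\mathcal R,\qquad\|\mathcal R\|_{H^{k-1}}\lesssim\|h\|_k+\kappa .
\end{equation}

\begin{proposition}\label{euler}
There are $c_1,C_1>0$ such that for every $j\ge1$ and every smooth symmetric $w$,
\begin{multline*}
\int_\B\varphi^{2j}\A^0_\infty\nabla^j\mathcal Aw\cdot\nabla^jw+\frac12\int_{\partial\B}\varphi^{2j}\mathbf n_i\A^0_\infty\C^i_\infty\nabla^jw\cdot\nabla^jw\\
\le-(c_1j-C_1)\int_\B\varphi^{2j}\A^0_\infty\nabla^jw\cdot\nabla^jw+C(j)\|w\|_{H^{j-1}}^2 .
\end{multline*}
\end{proposition}

\begin{proof}
We drop the subscript $\infty$. The matrices $\A^0\C^i$ are symmetric. After an integration by parts, the left side equals $-j\int\varphi^{2j}\mathcal Q$ plus errors, where
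\[
\mathcal Q=\sum_{|I|=j-1}\Big(\A^0\partial_l\C^i\,\partial_i\partial_Iw\cdot\partial_l\partial_Iw-\frac{\partial_i\varphi}\varphi\A^0\C^i\,\partial_l\partial_Iw\cdot\partial_l\partial_Iw\Big).
\]
The errors are bounded by $C\int\varphi^{2j}|\nabla^jw|^2$, with $C$ independent of $j$, and by $C(j)\|w\|_{H^j}\|w\|_{H^{j-1}}$. So it suffices to prove, with $c_2>0$ independent of $j$, that
\begin{equation}\label{Qpos}
\mathcal Q\ge c_2|\nabla^jw|^2-C(j)\sum_{l<j}|\nabla^lw|^2 .
\end{equation}

For $\m=0$, the components of $\chi$ are orthonormal for the measure $e^{-|\bar p|}d\bar p/8\pi$. Let $\mathbf S^i$ be the matrix of multiplication by $\bar p_i/|\bar p|$ between them. Its only nonzero entries equal $1/\sqrt3$, and couple $\bar p^0/\sqrt{12}$ with $\bar p_i/2$. Let a superscript $r$ denote contraction with $y/Z$, and let $\Gamma=(1-V^2)^{-1/2}$. Since $dp/p^0$ is Lorentz invariant,
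\begin{gather*}
\A^0=8\pi\Theta^3\Gamma(1+\mathbf u\cdot\mathbf S),\qquad\A^r=8\pi\Theta^3\Gamma(\mathbf S^r-V),\\
\A^i=8\pi\Theta^3\big(\mathbf S^i+\mathbf u_i+O(Z^2)\big).
\end{gather*}

Near the origin $\mathbf u=-\beta y+O(Z^3)$, so $\partial_l\C^i(0)=(1-\beta)\delta_{il}+\beta\mathbf S^l\mathbf S^i$. Hence, at $y=0$,
\[
\mathcal Q=8\pi\Theta^3\Big((1-\beta)|\nabla^jw|^2+\beta\sum_{|I|=j-1}|\mathbf S^i\partial_i\partial_Iw|^2\Big).
\]
By continuity, \eqref{Qpos} holds for $Z\le Z_0$, with $Z_0>0$ independent of $j$.

For $Z\ge Z_0$, symmetry gives $\nabla^jw=(y/Z)^{\otimes j}\partial_Z^jw$ up to lower derivatives. Up to such terms, $\mathcal Q=\varphi\,\A^0\partial_Z(\C^r/\varphi)\,\partial_Z^jw\cdot\partial_Z^jw$. Along a ray, $\A^0$ and $\C^r$ are diagonal in a fixed orthonormal eigenbasis of $\mathbf S^r$. The eigenvalues of $\mathbf S^r$ are $\sigma=0,\pm1/\sqrt3$, and those of $\C^r$ are the $\ell_\sigma$. So \eqref{Qpos} follows from \eqref{repel}.
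\end{proof}

From now on we fix $k\ge6$ with $c_1(k-1)-C_1\ge2\alpha$.

\begin{corollary}\label{semi}
The equation $\partial_sw=\mathcal Aw$ on $\B$ generates a semigroup $S(s)$ on the symmetric functions in $H^{k-1}$. There are $\varsigma\in(\frac34\alpha,\alpha)$ and a projection $\Pi$ of finite rank, commuting with $S(s)$, such that
\[
\|S(s)(1-\Pi)\|\lesssim e^{-\varsigma s},\qquad\|S(-s)\Pi\|\lesssim e^{\varsigma s}\qquad(s\ge0).
\]
\end{corollary}

\begin{proof}
The system is symmetric hyperbolic. On $\partial\B$ the matrix $\mathbf n_i\A^0_\infty\C^i_\infty=\int(3+\hat p\cdot\mathbf n)\chi\otimes\chi\,\M\,dp$ is positive. So solutions in $\B$ are unique, and are obtained by extending the coefficients and the data to $\R^3$. Proposition \ref{euler} and the usual $H^{k-2}$ estimate give
\[
\|S(s)w\|_{H^{k-1}}\le Ce^{-2\alpha s}\|w\|_{H^{k-1}}+Ce^{Cs}\|w\|_{H^{k-2}}.
\]
Hennion's theorem \cite{He} states the following. Suppose that $\|T^nw\|\le Cr^n\|w\|+C_n|w|$ for all $n$, where the unit ball of $\|\cdot\|$ is precompact for $|\cdot|$. Then the essential spectral radius of $T$ is at most $r$. Hence the spectrum of $S(1)$ in $\{|z|>e^{-2\alpha}\}$ consists of isolated eigenvalues of finite multiplicity. Choose $\varsigma$ so that the circle $|z|=e^{-\varsigma}$ avoids them, and let $\Pi$ be the spectral projection for its exterior.
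\end{proof}

\section{$H^k$ estimates for the remainder}\label{shk}

Since $L(\M\chi)=0$, inserting \eqref{dec} in \eqref{main} gives
\begin{equation}\label{heq}
(\D+\Y)h+\Mt\chi\cdot\big(\partial_s+(y+c\hat p)\cdot\nabla_y\big)w=\frac1\kappa Lh+G,
\end{equation}
where
\begin{align*}
G={}&-\D\M-\D(\Mt\chi)\cdot w-\Y(\M+\Mt\chi\cdot w)\\
&+\frac{e^\mu-1}\kappa Lh+\frac{e^\mu}\kappa\big[L(\kappa^2W\chi)\cdot w+Q(f,f)\big].
\end{align*}

\begin{proposition}\label{energy}
Let $s_0$ be large, and let $\F$ be a smooth symmetric solution on $[s_0,s_1]\times\B$. Assume that $\|w\|_{H^k}+\|h\|_k\le\kappa^{1/2}$ at $s=s_0$, and that
\begin{equation}\label{boot}
\|w\|_{H^{k-1}}\le2\kappa^{3/4}\qquad\text{on }[s_0,s_1].
\end{equation}
Then, for $s\in[s_0,s_1]$,
\begin{equation}\label{concl}
\|w\|_{H^k}+\|h\|_k\lesssim\kappa^{1/2},\qquad\int_s^{\min\{s+1,s_1\}}\|h\|_k\,ds'\lesssim\kappa(s).
\end{equation}
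\end{proposition}

\begin{proof}
By a continuity argument we may assume that $\|w\|_{H^k}+\|h\|_k\le\kappa^{1/4}$. Then \eqref{coef} and \eqref{pert} hold, and $\|\partial_sw\|_{H^{k-1}}\lesssim1$ by \eqref{duh}. We write $\mathrm{Err}$ for any quantity bounded by
\[
C\big(\kappa+\|h\|_k+\Lambda^2\kappa^{-3/4}\|h\|_k^2\big).
\]

{\it Step 1. The source term.} In a product carrying at most $k$ derivatives, one factor carries at most $k/2\le k-3$ of them, and we estimate it in $L^\infty_y$. The derivatives $\partial_IK_J$ of $\M$ and of $\Mt\chi$ are $O(1)$ in $|\cdot|_*$, and those of $\kappa^2W\chi$ are $O(\kappa)$. So \eqref{bil}, \eqref{leib} and \eqref{logs} give $\|Lh\|_k\lesssim\|h\|_k$, $\|L(\kappa^2W\chi)\cdot w\|_k\lesssim\kappa$, and
\[
\|Q(f,f)\|_k\lesssim\|w\|_{H^{k-1}}\|w\|_{H^k}+\Lambda^2(\|w\|_{H^k}+\|h\|_k)\|h\|_k\lesssim\kappa+\Lambda^2\kappa^{1/4}\|h\|_k .
\]
Here we used \eqref{boot}. With \eqref{coef} we obtain
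\begin{equation}\label{G}
\|G\|_k\lesssim1+\Lambda^2\kappa^{-3/4}\|h\|_k .
\end{equation}

{\it Step 2. The microscopic part.} Let $|I|+|J|=l\le k$ and $h_{IJ}=\partial_IK_Jh$. Apply $\partial_IK_J$ to \eqref{heq}, multiply by $\varphi^{2k}h_{IJ}/\Mt$ and integrate. We treat the terms in turn.

The commutator of $\partial_IK_J$ with $\D+\Y$, applied to $h$, is $O(\Lambda^2\|h\|_k)$ in $\|\cdot\|_0$. By \eqref{logs}, the transport terms therefore give
\[
\frac12\frac d{ds}\int_\B\varphi^{2k}|h_{IJ}|_*^2+\frac12\int_{\partial\B}\!\int\varphi^{2k}(3+c\hat p\cdot\mathbf n)\frac{h_{IJ}^2}{\Mt}+\mathrm{Err}.
\]

By \eqref{bil} and \eqref{leib}, $\|[\partial_IK_J,L]h\|_0\lesssim\|h\|_{l-1}$, with the convention $\|h\|_{-1}=0$. The moments $\int\psi h_{IJ}\,dp$ vanish if $J$ is empty. Otherwise they are $O(|\partial_Ih|_*)$, by integration by parts in $p$. So by \eqref{coer} the collision term is at most
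\[
-\frac{c_0}{2\kappa}\int_\B\varphi^{2k}|h_{IJ}|_*^2+\frac C\kappa\|h\|_{l-1}^2 .
\]

The term $G$ contributes $\mathrm{Err}$, by \eqref{G}. The term with $w$ also contributes $\mathrm{Err}$, unless $|I|=k$ and all the derivatives fall on $w$. In that case $\int\chi\,\partial_Ih\,dp=0$ removes the part $\partial_s+y\cdot\nabla_y$. What remains on the left side is
\[
T_1=\sum_{|I|=k}\int_\B\!\int\varphi^{2k}c\,\hat p_i\,(\chi\cdot\partial_i\partial_Iw)\,\partial_Ih .
\]

{\it Step 3. The macroscopic part.} Apply $\nabla^k$ to \eqref{weq}, multiply by $\varphi^{2k}\A^0\nabla^kw$ and integrate. The matrices $\A^0\C^i$ are symmetric. So by \eqref{pert} the volume terms differ by $O(\kappa)$ from those in Proposition \ref{euler}. Let $\mathcal E_w=\frac12\int_\B\varphi^{2k}\A^0\nabla^kw\cdot\nabla^kw$. Since $\|w\|_{H^{k-1}}^2\le\kappa$, we obtain
\[
\frac{d\mathcal E_w}{ds}+2\alpha\mathcal E_w+\frac12\sum_{|I|=k}\int_{\partial\B}\!\int\varphi^{2k}(3+c\hat p\cdot\mathbf n)\Mt(\chi\cdot\partial_Iw)^2+T_2\le\mathrm{Err},
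\]
where
\[
T_2=\sum_{|I|=k}\int_\B\!\int\varphi^{2k}c\,\hat p_i\,(\chi\cdot\partial_Iw)\,\partial_i\partial_Ih .
\]

{\it Step 4. Conclusion.} Each of $T_1$ and $T_2$ contains $k+1$ derivatives, but their sum is a boundary term plus $\mathrm{Err}$. We use $\int\chi\,\partial_Ih\,dp=0$ once more. The three boundary terms with $|I|=k$ then add up to
\[
\frac12\sum_{|I|=k}\int_{\partial\B}\!\int\varphi^{2k}(3+c\hat p\cdot\mathbf n)\frac{(\Mt\chi\cdot\partial_Iw+\partial_Ih)^2}{\Mt}\ge0 .
\]
The other boundary terms are nonnegative by themselves. For a large constant $A_1$, put
\[
\mathcal E=\mathcal E_w+\frac12\sum_{|I|+|J|\le k}A_1^{k-|I|-|J|}\int_\B\varphi^{2k}|h_{IJ}|_*^2 .
\]
Each term $C\kappa^{-1}\|h\|_{l-1}^2$ is absorbed by the dissipation at lower orders. Moreover, $\mathrm{Err}\le c'\kappa^{-1}\|h\|_k^2+C(c')\kappa$ for any $c'>0$, once $s_0$ is large. Hence, for some $c_3>0$,
\[
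\frac{d\mathcal E}{ds}+2\alpha\mathcal E+\frac{c_3}\kappa\|h\|_k^2\lesssim\kappa .
\]
Since $\kappa=\varepsilon e^{-\alpha s}$, Gr\"onwall's inequality gives $\mathcal E\lesssim\kappa$. With \eqref{boot}, this is the first bound in \eqref{concl}, and it closes the continuity argument. Integration over a unit time interval gives $\int\|h\|_k^2\,ds'\lesssim\kappa^2$, and the second bound follows.
\end{proof}

\section{Construction of the solution in the cone}\label{scone}

Smooth functions are dense in $H^{k-1}$. So there is a finite dimensional space $\mathcal V$ of smooth symmetric functions which $\Pi$ maps isomorphically onto its range. Fix a smooth radial function $\rho_0(p)\ge0$, not identically zero and supported in $1<|p|<2$. For $a\in\mathcal V$ define, at time $s_0$,
\[
f_a=\rho_0\,\chi\cdot\Big(\int\rho_0\,\chi\otimes\chi\,dp\Big)^{-1}\A^0a .
\]
The macroscopic part of $f_a$ is $a$, and $\|f_a\|_k\lesssim\|a\|$ for any fixed norm on $\mathcal V$.

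\begin{proposition}\label{global}
Let $s_0$ be large and $\kappa_0=\kappa(s_0)$. Let $f_*$ be smooth and symmetric, with $\|f_*\|_k\le\kappa_0$ and $|f_*|\le\M/2$. Then there is $a\in\mathcal V$ with $\|a\|\lesssim\kappa_0$ such that the solution with $\F(s_0)=\M+f_*+f_a\ge0$ exists on $[s_0,\infty)\times\B$ and satisfies $\|f\|_k\lesssim\kappa^{1/2}$.
\end{proposition}

\begin{proof}
Let $\|a\|\le\kappa_0^{7/8}$. The data are nonnegative, and $w(s_0)=w_*+a$ with $\|w_*\|_{H^k}\lesssim\kappa_0$. Put
\[
\mathcal N_a(s)=\sup_{s_0\le s'\le s}\kappa(s')^{-3/4}\|w(s')\|_{H^{k-1}} .
\]
Let $s_a\le\infty$ be the first time at which $\mathcal N_a=2$. By Lemma \ref{local} and Proposition \ref{energy}, the solution exists up to $s_a$, including $s_a$ if it is finite. Define $\theta_a=\min\{1,2-\mathcal N_a\}$ before $s_a$, and $\theta_a=0$ afterwards. By \eqref{duh} and \eqref{concl},
\begin{equation}\label{Rint}
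\int_s^{s+1}\mathbf 1_{\{s'<s_a\}}\|\mathcal R\|_{H^{k-1}}\,ds'\lesssim\kappa(s).
\end{equation}
Define
\[
\Phi(a)=-(\Pi|_{\mathcal V})^{-1}\Big(\Pi w_*+\int_{s_0}^\infty S(s_0-s)\Pi\mathcal R(s)\,\theta_a(s)\,ds\Big).
\]
Since $\varsigma<\alpha$, Corollary \ref{semi} and \eqref{Rint} give $\|\Phi(a)\|\lesssim\kappa_0$.

The map $\Phi$ is continuous. Indeed, if $a'\to a$, then the solutions converge in $X^k$ on compact subintervals of $[s_0,s_a]$. If $s_a$ is finite, then $\theta_{a'}(s)\le\theta_{a'}(s_a)\to0$ for $s\ge s_a$. The tail of the integral is uniformly small by \eqref{Rint}. So Brouwer's theorem gives a fixed point $a$, and $\|a\|\lesssim\kappa_0$.

For this $a$, as long as $\mathcal N_a(s)\le1$, Duhamel's formula gives
\begin{align*}
\Pi w(s)&=-\int_s^\infty S(s-s')\Pi\mathcal R\,\theta_a\,ds',\\
(1-\Pi)w(s)&=S(s-s_0)(1-\Pi)w(s_0)+\int_{s_0}^sS(s-s')(1-\Pi)\mathcal R\,ds' .
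\end{align*}
Hence $\|w(s)\|_{H^{k-1}}\lesssim\kappa_0e^{-\varsigma(s-s_0)}\le\kappa_0^{1/4}\kappa(s)^{3/4}$. For large $s_0$ this gives $\mathcal N_a(s)\le\frac12$. Therefore $s_a=\infty$, and \eqref{concl} holds for all $s\ge s_0$.
\end{proof}

\section{Proof of the main result}\label{smain}

\begin{proof}[Proof of Theorem \ref{result}]
{\it Step 1. The development $\mathcal M_0$.} Let $s_0$ be large and $\tau_0=e^{-s_0}$. Take $a$ from Proposition \ref{global}, with $f_*=0$. Extend a basis of $\mathcal V$ smoothly and symmetrically to $|y|\le5$. Multiply $\M+f_a$ by a radial cutoff which equals $1$ for $|y|\le3$ and $0$ for $|y|\ge4$. This defines $F$ on $\Sigma$, and \eqref{field} defines the rest of the data. They are bounded in $X^k$ on $\{|y|\le5\}$, uniformly in $s_0$.

Lemma \ref{local} on this ball gives a solution for a short time. Since $Q$ is local in $x$, the $L^2$ estimate for $F$ outside the outgoing light cone from $r=4\tau_0$ shows that $F=0$ there. The solution is then Reissner-Nordstr\"om in that region, and we continue it as such to the whole exterior of the light cone. On $\B$ it agrees with the solution of Proposition \ref{global}, by uniqueness. Let $\mathcal M_0$ be the union of these three regions, without their future boundaries. Each of them contains the causal past of its points, so $\mathcal M_0$ is a development.

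By $\|f\|_k\lesssim\kappa^{1/2}$ and the Sobolev inequality, the rescaled current and stress tensor of the particles converge uniformly to those of the profile. The rescaled electromagnetic stress is $O(\gamma_2)$. The limiting stress tensor has energy density $24\pi\Theta^4$ and pressure $8\pi\Theta^4$. Since $R_{ab}R^{ab}=64\pi^2T_{ab}T^{ab}$, we obtain \eqref{blow}.

Let $\Sigma'$ be the union of $\{r=2|t|,\ -\tau_0\le t<0\}$ and $\Sigma\cap\{r\ge2\tau_0\}$. It is spacelike, because $c=1+O(\gamma_1)$ in $\mathcal C$. Let $m_0(r)$, $0<r<\infty$, be the Hawking mass along $\Sigma'$. The total charge is $O(\tau_0^{3-3\beta})$. So \eqref{fields} gives
\begin{equation}\label{mass}
0\le m_0(r)\lesssim\min\{r,\tau_0\}^{3-4\beta},\qquad \sup_r\frac{m_0}r+\int_0^\infty\frac{m_0}{r^2}\,dr\lesssim\tau_0^{2-4\beta}.
\end{equation}
Also $2m/r\lesssim\tau_0^{2-4\beta}$ in $\mathcal C$. For small $\tau_0$, this proves (i) and (ii).

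{\it Step 2. Null coordinates.} Let $\mathcal M\supset\mathcal M_0$ be a development. By \eqref{blow}, no sequence in $\mathcal C$ with $t\to0$ converges in $\mathcal M$, so $\mathcal C$ is closed. Each component of the center of $\mathcal M$ is an inextendible timelike geodesic, and must meet $\Sigma$. Hence the center is the line $r=0$ of $\mathcal C$. Every past inextendible causal curve from a point outside $\mathcal C$ meets $\Sigma'$.

The quotient of the future of $\Sigma'$ by rotations therefore carries global null coordinates, as in \cite{Da}. We label the outgoing ray through the point of $\Sigma'$ of radius $r$ by $u=-r$, and the ingoing ray by $v=r$. The quotient becomes a subset of
\[
\{u<0,\ u+v\ge0\}
\]
which contains, with each point, the triangle between that point and $\Sigma'=\{u+v=0\}$. The metric is $-\Omega^2du\,dv+r^2d\omega^2$. At the corner of $\Sigma'$ the labels $u,v$ are only piecewise smooth. This is harmless, since the inequalities \eqref{ee} below are invariant under relabeling.

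On $\Sigma'$ we have $dt/dr=-\sigma$ with $\sigma\in\{0,\frac12\}$. This gives $\partial_vr=(1-c\sigma)/2$ and $\partial_ur=-(1+c\sigma)/2$, so
\begin{equation}\label{init}
\tfrac18\le\partial_vr\le\tfrac12,\qquad-1\le\partial_ur<0\qquad\text{on }\Sigma'.
\end{equation}
The Hawking mass satisfies $1-2m/r=-4\Omega^{-2}\partial_ur\,\partial_vr$. Since $F\ge0$, the total stress tensor has $T_{uu},T_{uv}\ge0$. The Einstein equations give
\begin{equation}\label{ee}
\begin{aligned}
\partial_u(\Omega^{-2}\partial_ur)&=-4\pi r\Omega^{-2}T_{uu}\le0,\\
\partial_um&=8\pi r^2\Omega^{-2}(T_{uv}\partial_ur-T_{uu}\partial_vr),\\
\partial_u\partial_vr&=-\frac{\Omega^2m}{2r^2}+4\pi rT_{uv}\ge\frac{2m\,\partial_ur\,\partial_vr}{r^2(1-2m/r)},
\end{aligned}
\end{equation}
the last expression being defined where $2m<r$. By the first line, $\partial_ur<0$ everywhere.

{\it Step 3. Absence of trapped spheres.} We run a continuity argument in $u+v$ on each triangle, assuming
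\[
r\ge v/32,\qquad2m/r\le\tfrac12 .
\]
Then $\partial_vr>0$, so $\partial_um\le0$ and $m(u,v)\le m_0(v)$. By \eqref{ee},
\[
\partial_u\log\partial_vr\ge\frac{4m_0(v)}{r^2}\,\partial_ur .
\]
We integrate along the ingoing ray, and use \eqref{init} and \eqref{mass}. For small $\tau_0$ this gives $\partial_vr\ge\frac18e^{-4m_0(v)/r}\ge\frac1{16}$. Integration along the outgoing ray now gives
\begin{equation}\label{notrap}
r\ge|u|+\frac{v-|u|}{16}\ge\frac v{16},\qquad\frac{2m}r\le\frac{32m_0(v)}v\lesssim\tau_0^{2-4\beta}.
\end{equation}
Both assumptions are improved. So \eqref{notrap} holds in the whole future of $\Sigma'$.

{\it Step 4. Incompleteness of null infinity.} The function $\partial_vr/(1-2m/r)=-\Omega^2/(4\partial_ur)$ is nonincreasing in $u$, by \eqref{ee}. It is at most $1$ on $\Sigma'$. Hence \eqref{ee} and \eqref{notrap} give
\[
\partial_v\log|\partial_ur|\le\frac{2m_0(v)}{r^2}\le\frac{512\,m_0(v)}{v^2}.
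\]
By \eqref{init} and \eqref{mass}, it follows that $|\partial_ur|\le2$ everywhere.

The cone $\mathcal H$ is $\{u=-5\tau_0\}$. It lies in the Reissner-Nordstr\"om region and reaches $r=\infty$. Along an ingoing ray from $\mathcal H$, the coordinate $u$ stays in $[-5\tau_0,0)$. So $r$ decreases by at most $10\tau_0$. The vector $\Omega^{-2}\partial_u$ is geodesic, so the first line of \eqref{ee} shows that $\dot r\le-1$ along the ray. Its affine length is thus at most $10\tau_0$. This proves (iii).
\end{proof}

\section{Appendix}

\subsection{Appendix 1: Estimates of the collision operator}
We prove Lemma \ref{coll}. Integration in the center of momentum frame gives
\begin{equation}\label{nu}
\nu[G](p)=4\pi\int\sqrt{(1-\hat p\cdot\hat q)^2-(1-|\hat p|^2)(1-|\hat q|^2)}\;G(q)\,dq .
\end{equation}
Hence $|\nu[G]|\le8\pi\|G\|_{L^1}$ and $\|Q^+(F,G)\|_{L^1}\le8\pi\|F\|_{L^1}\|G\|_{L^1}$. Also $\nu[\M]\ge\nu_0>0$, uniformly for $|y|\le5$ and small $\m$. We shall use $\mathsf s\le4\min\{p^0q^0,p'^0q'^0\}$.

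Fix $p\neq p'$ and put $d=|p-p'|$. In bipolar coordinates about the axis $p-p'$, with azimuth $\theta$, we have $dq=q^0q'^0d^{-1}dq^0dq'^0d\theta$. So
\begin{equation}\label{bip}
\int\frac{dq}{q^0}\frac{dq'}{q'^0}\,\delta^{(4)}(p+q-p'-q')\,(\cdots)=\frac1d\int dq'^0\int_0^{2\pi}d\theta\,(\cdots).
\end{equation}
The range of integration is $q^0+q'^0\ge d\,[1+4\m^2/(d^2-(p^0-p'^0)^2)]^{1/2}$, where $q^0=q'^0-p^0+p'^0$. For $F\ge0$ and $G=G(p^0)\ge0$, this gives
\begin{equation}\label{carl}
Q^+(F,G)(p)\le\frac{8\pi}{p^0}\int\frac{F(p')}{|p-p'|}\int_{(p^0-p'^0)_+}^\infty\sigma G(\sigma)\,d\sigma\,dp' .
\end{equation}

{\it Step 1. Proof of \eqref{bil}.} We claim that $Q^+(W,W)\lesssim W$. For $p^0\le2$ this follows from $W(p')W(q')\le W(q)$. For $p^0\ge2$ we may assume by symmetry that $q'^0\ge p^0/2$. Then \eqref{carl} gives the bound $C(p^0)^{-2}(p^0)^{2-N}$.

Since $\M\lesssim W$ and $Q^+(\M,\M)=\nu[\M]\M$, it follows that $Q^+(\Mt,\Mt)\lesssim\Mt$. By the Cauchy-Schwarz inequality,
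\[
|Q^+(f,g)|^2\le Q^+(\Mt,\Mt)\,Q^+(f^2/\Mt,\,g^2/\Mt).
\]
Dividing by $\Mt$ and integrating gives \eqref{bil} for $Q^+$. The loss term is bounded using $\|g\|_{L^1}\lesssim|g|_*$. The same proof applies to $W$.

{\it Step 2. The spectral gap for small mass.} Write $\|\phi\|_G^2=\int G\phi^2dp$. We claim that, for some $c_4>0$ and all small $\m$,
\begin{equation}\label{gap}
\int\phi\,L(\M\phi)\,dp\le-c_4\|\phi\|_\M^2+C\Big|\int\psi\M\phi\,dp\Big|^2 .
\end{equation}
The left side is the usual nonpositive Dirichlet form. It is Lorentz invariant, and bounded boosts and dilations change the norms by bounded factors. So we may take $\M=e^{-p^0}$. Then $L_\m=\M^{-1/2}L\M^{1/2}$ is self-adjoint on $L^2$. It equals $-\nu[\M]$ plus the integral operator with kernel $k_2-k_1$. Here $|k_1|\lesssim e^{-(|p|+|p'|)/2}$, and by \eqref{bip}
\[
k_2(p,p')=\frac2{p^0p'^0d}\iint\mathsf s\,e^{-(q^0+q'^0)/2}\,dq'^0d\theta\lesssim\frac{e^{-|p-p'|/4}}{\sqrt{|p||p'|}\,|p-p'|}.
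\]
This majorant does not depend on $\m$. It is square integrable on bounded sets, and its part with $|p|+|p'|>R$ defines an operator of norm $O(R^{-1/2})$.

As $\m\to0$, the kernels converge almost everywhere. By \eqref{nu}, $\nu[\M]$ converges uniformly to a positive constant. So $L_\m\to L_0$ in operator norm, and $L_0$ is a negative constant plus a compact operator. It is now enough to show that $\ker L_0$ is spanned by $\sqrt\M\psi$. Indeed, $L_\m$ then has exactly five eigenvalues near $0$, and the collision invariants account for all of them.

Let $\m=0$, and let $\phi(p)+\phi(q)$ be conserved in almost every collision. After mollifying over the Lorentz group, we may assume that $\phi$ is smooth for $p\ne0$. Then $\phi(p)+\phi(q)=\Psi(p^\alpha+q^\alpha)$, with $\Psi$ smooth on the open future cone. The Hessian $H$ of $\Psi$ vanishes on pairs of vectors tangent to the null cone at $p$ and at $q$. In the center of momentum frame, these tangent spaces are spanned by $(1,\pm\omega)$ and by the vectors $(0,e)$ with $e\perp\omega$. Here $\omega\in\mathbb S^2$ is arbitrary. The pairs $(0,e),(0,e)$ give $H_{ij}=0$. The pairs $(1,\omega),(0,e)$ then give $H_{0i}=0$, and $(1,\omega),(1,-\omega)$ gives $H_{00}=0$. So $\Psi$ and $\phi$ are affine. This proves \eqref{gap}.

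{\it Step 3. Proof of \eqref{coer}.} By \eqref{carl},
\[
\limsup_{|p|\to\infty}\frac{Q^+(\M,W)}W\le\frac{8\pi}{N-2}\|\M\|_{L^1},
\]
uniformly in $y$ and $\m$. Also $|Q^+(\M,W\phi)|^2\le Q^+(\M,W)\,Q^+(\M,W\phi^2)$. Choosing first $N$ and then $R$ large, we get
\[
2\int_{|p|>R}|\phi\,Q^+(\M,W\phi)|\,dp\le\frac{\nu_0}4\|\phi\|_W^2 .
\]
The integral over $|p|\le R$ is $O(\|\phi\|_W\|\phi\|_\M)$, and so is $\int\phi\,\M\nu[W\phi]\,dp$. Hence
\begin{equation}\label{tail}
\int\phi\,L(W\phi)\,dp\le-\frac{\nu_0}2\|\phi\|_W^2+C\|\phi\|_\M^2 .
\end{equation}
Now let $f=\Mt\phi$, so that $|f|_*^2=\|\phi\|_\M^2+\kappa^2\|\phi\|_W^2$. Add \eqref{gap} to $\kappa^2$ times \eqref{tail}, and use $|\int\psi\M\phi|\le|\int\psi f|+C\kappa^2\|\phi\|_W$. For small $\kappa$ this gives \eqref{coer}. \qed

\subsection{Appendix 2: Construction of the profile}
We prove Proposition \ref{profile}. The notation here is local to this appendix. Matching at the sonic point between two consecutive resonances is the strategy of \cite{MRRS,SWZ}. We control the resonant coefficients indirectly, through a positivity property of a separatrix.

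The massless Euler system follows from $\partial_\alpha(T^3u^\alpha)=0$ and $\partial_\alpha(Tu_\beta)=\partial_\beta(Tu_\alpha)$. Indeed, these give $\partial_\alpha(4T^4u^\alpha u_\beta)=-\partial_\beta T^4$. With $V=\tanh\vartheta$, they reduce to
\begin{equation}\label{Th}
\begin{aligned}
3(Z-V)\partial_Z\log\Theta&=(1-ZV)\partial_Z\vartheta+2V/Z-3\beta,\\
(1-ZV)\partial_Z\log\Theta&=\beta V+(Z-V)\partial_Z\vartheta .
\end{aligned}
\end{equation}
Eliminating $\Theta$ gives the equation of \cite{SWZ}:
\begin{equation}\label{ode}
\partial_Z\vartheta=\frac{3\beta(1-V^2)-2V(1-ZV)/Z}{(1-ZV)^2-3(Z-V)^2}.
\end{equation}
For $0<Z<1$ put $Z=\tanh\zeta$, $z=1/Z$, $X=\zeta-\vartheta$, $\xi=\tanh X$ and $b=3-3\beta$. Then
\begin{equation}\label{X}
X'=\frac{dX}{d\zeta}=\frac{b(1-\xi^2)-2\xi z}{1-3\xi^2}.
\end{equation}
We take $b\in(\sqrt3,2)$ close to $\sqrt3$. The sonic point is $\xi=1/\sqrt3$, $z=b/\sqrt3$, and we call its coordinates $\zeta_1$, $Z_1$ and $X_1$.

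We use the theorem of Briot and Bouquet \cite{Hi} on analytic equations
\begin{equation}\label{BB}
\eta\frac{dY}{d\eta}=\nu Y+O(|\eta|+Y^2).
\end{equation}
It states that every formal power series solution with $Y(0)=0$ converges. If $\nu$ is not a positive integer, there is exactly one such solution, and it depends analytically on parameters.

{\it Step 1. Two solutions reaching the sonic point.} At $Z=0$, equation \eqref{ode} has the form \eqref{BB} with $\nu=-2$. So it has an odd analytic solution with $V'(0)=\beta$. Call the corresponding solution of \eqref{X} $X_0$.

Next, let $t=e^{-2\zeta}$ and $U=\xi/(1-\xi)$. Then \eqref{X} reads
\begin{equation}\label{U}
b\Big(\frac1U+\frac1{1+U}\Big)=\frac{2(1+t)}{1-t}+2t\frac d{dt}\log\frac{(1+U)^3}{U(1+2U)}.
\end{equation}
Let $\xi_*\in(1/\sqrt3,1)$ solve $b(1-\xi_*^2)=2\xi_*$, and let $U_*$ be the corresponding value of $U$. Put
\begin{gather*}
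a_1=U_*^{-1},\qquad a_2=(U_*+\tfrac12)^{-1},\qquad a_3=(U_*+1)^{-1},\\
d_j=a_1^j+a_2^j-3a_3^j,\qquad e_j=b(a_1^{j+1}+a_3^{j+1}).
\end{gather*}
Then $b(a_1+a_3)=2$. With $U=U_*-\omega$, the logarithm in \eqref{U} is a constant plus $\sum d_j\omega^j/j$. It equals $-\log(\xi-\xi^3)$, which is minimal at $\xi=1/\sqrt3$, so $d_1<0$. Thus \eqref{U} has the form \eqref{BB} with $\nu<0$. It has an analytic solution $\omega=\sum_{n\ge1}\omega_nt^n$, and
\begin{equation}\label{rec}
(e_1+2n|d_1|)\,\omega_n=4+\sum_{j=2}^n\Big(\fr{2n}jd_j-e_j\Big)(\omega^j)_n .
\end{equation}
Here $(\cdot)_n$ denotes the coefficient of $t^n$. Call the corresponding solution of \eqref{X} $X_\infty$. Since $\nu<0$, it is the only solution with $\xi\to\xi_*$ as $\zeta\to\infty$.

Both $X_0$ near $\zeta=0$ and $X_\infty$ near $\zeta=\infty$ lie in the region $0<X'<1$. This region lies between the curves
\[
z=z_0(\xi)=\frac{b(1-\xi^2)}{2\xi}\quad(X'=0),\qquad z=z_0(\xi)+\frac{3\xi^2-1}{2\xi}\quad(X'=1),
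\]
which meet only at the sonic point. On the first curve, $(z-z_0(\xi))'=1-z^2<0$. With $a=(1-\xi z)/(1-\xi^2)$, we have
\[
1-X'=\frac{(1-\xi^2)(3\beta-2a)}{1-3\xi^2}.
\]
So the second curve is $a=3\beta/2\in(0,1)$, and on it a direct computation gives $a'=-a(1-a)(1-\xi^2)/\xi<0$.

Hence the part of the region with $\xi<1/\sqrt3$ is invariant for increasing $\zeta$, and there $z>b/\sqrt3$. The part with $\xi>1/\sqrt3$ is invariant for decreasing $\zeta$, and there $z$ is bounded. It follows that $X_0$ reaches the sonic point from the left and $X_\infty$ from the right, both with $0<X'<1$.

{\it Step 2. Behavior at the sonic point.} Put $\eta=\zeta-\zeta_1$ and $X=X_1+\eta S$. For $S$ in compact subsets of $(0,\infty)$, equation \eqref{X} gives
\[
\eta\frac{dS}{d\eta}=\frac{(S-S_-)(S_+-S)}S+O(\eta),\qquad S_\pm=\frac b3\pm\sqrt{\frac{9-b^2}{18}},
\]
and $0<S_-<1<S_+$. Along $X_0$ and $X_\infty$ we have $0<S<1$. Moreover $S$ is bounded below, since \eqref{X} gives $|X'|>1$ when $S$ and $\eta$ are small. Hence $S\to S_-$ as $\eta\to0$. The function $Y=S-S_-$ solves \eqref{BB} with $\nu=S_+/S_--1$. As $b$ decreases to $\sqrt3$, $\nu$ increases to $\infty$, and we use $\nu$ as the parameter.

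Let $\nu>1$. A solution of \eqref{BB} which tends to $0$ is $O(\eta)$. The difference $D$ of two such solutions satisfies $\eta D'=(\nu+O(\eta))D$. For noninteger $\nu$, let $Y_a=\sum y_j\eta^j$ be the analytic solution. Then
\[
C=\lim_{\eta\to0^\pm}|\eta|^{-\nu}(Y-Y_a)
\]
exists, and vanishes only if $Y=Y_a$. This defines $C_0(\nu)$ for $X_0$, where $\eta<0$, and $C_\infty(\nu)$ for $X_\infty$, where $\eta>0$. Both are continuous on each interval $(n,n+1)$.

Now let $|\nu-n|\le\frac18$ for an integer $n\geq2$, and put $\tilde Y=Y-\sum_{j<n}y_j\eta^j$. Then, uniformly in $\nu$,
\[
\eta\tilde Y'=(\nu+O(\eta))\tilde Y+r(\nu)\eta^n+O(\eta^{n+1}),
\]
where $r$ is continuous and $y_n=r(\nu)/(n-\nu)$. Let $r_n=r(n)$. Integrating from a fixed small $\eta=\pm\eta_0$ gives $\tilde Y=O(|\eta|^{n-1/4})$. For $\nu\ne n$, the function $|\eta|^{-\nu}(\tilde Y-y_n\eta^n)$ therefore has derivative $O(|\eta|^{-3/8})$, and its limit at $0$ is $C$. So $C=-(\pm1)^ny_n\eta_0^{n-\nu}+O(1)$. That is,
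\begin{equation}\label{pole}
(\nu-n)C_\infty(\nu)\to r_n,\qquad(\nu-n)C_0(\nu)\to(-1)^nr_n\qquad\text{as }\nu\to n .
\end{equation}
If $\nu=n$ and $r_n=0$, the same argument shows that $\tilde Y/\eta^n$ has a limit. There is then a formal, hence analytic, solution with this coefficient of $\eta^n$, and it must equal $Y$.

{\it Step 3. $X_\infty$ is not analytic at the sonic point.} We first show that $\omega_n>0$ for all $n$. At $b=\sqrt3$ we have $a_1=\sqrt3-1$, $a_2=a_1^2$, $a_3=a_1/\sqrt3$ and $d_1=0$. Hence
\[
e_1=1.237\ldots,\quad d_2=0.287\ldots,\quad e_2=0.810\ldots,\quad d_3=0.319\ldots,\quad e_3=0.552\ldots
\]
and $\omega_1=4/e_1=3.232\ldots$. So for $b$ close to $\sqrt3$,
\[
4+(2d_2-e_2)\omega_1^2>0,\qquad3d_2>e_2,\qquad2d_3>e_3 .
\]
Moreover,
\[
a_3^{-j}(2d_j-e_j)=ba_3(a_1/a_3)^j+2(a_2/a_3)^j-6-ba_3
\]
increases with $j$. Hence $2d_j>e_j$ for all $j\ge3$. Thus $\omega_1,\omega_2>0$, and for $n\ge3$ all the coefficients in \eqref{rec} are positive. The claim follows by induction.

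Suppose that $\omega$ is analytic on $[0,t_1]$, where $t_1=e^{-2\zeta_1}$. By Pringsheim's theorem, its series converges at some $t>t_1$. At the sonic point the logarithm in \eqref{U} is stationary in $\omega$, so $\sum_{j\ge2}d_j\omega(t_1)^{j-1}=|d_1|$. Since $\omega(t)>\omega(t_1)$, the positive numbers
\[
\pi_i=|d_1|^{-1}t^i\sum_{j=2}^{i+1}d_j(\omega^{j-1})_i
\]
satisfy $\sum_{i=1}^J\pi_i>1$ for some $J$. For $n>2J$ we have $(\omega^j)_n\ge j\sum_{i\le J}(\omega^{j-1})_i\,\omega_{n-i}$. So \eqref{rec} gives, for all large $n$,
\[
\omega_nt^n\ge\sum_{i=1}^J\big(\pi_i-O(1/n)\big)\omega_{n-i}t^{n-i}\ge\min_{1\le i\le J}\omega_{n-i}t^{n-i}.
\]
Then $\omega_nt^n$ does not tend to $0$, which is a contradiction.

{\it Step 4. Matching.} By Steps 2 and 3, $C_\infty(\nu)\ne0$ for large noninteger $\nu$, and $r_n\ne0$ for large $n$. By \eqref{pole}, the sign of $C_\infty$ on $(n,n+1)$ is that of $r_n$, and also that of $-r_{n+1}$. So the signs of the $r_n$ alternate. Fix a large $n$ with $r_n<0<r_{n+1}$. Then $C_\infty<0$ on $(n,n+1)$. By \eqref{pole} again, $(-1)^nC_0$ passes from $-\infty$ to $+\infty$ on this interval. Choose $\nu$ with $C_0(\nu)=0$. For this value, $X_0$ continues analytically through the sonic point to a solution $X$, and $X>X_\infty$ for small $\eta>0$.

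{\it Step 5. Continuation to all $Z$.} The inequality $X>X_\infty$ persists for $\zeta>\zeta_1$. Since $z_0$ is decreasing, it implies $X'>0$. So $X$ exists for all $\zeta$, and $\xi$ increases to a limit. By \eqref{X} this limit is $\xi_*$ or $1$, and $\xi_*$ is excluded by the uniqueness of $X_\infty$. Hence $\xi\to1$ and $X'\to1$. Then $\vartheta'=O(1-\xi)+O(z-1)$ decays exponentially, and $V$ has a limit in $(-1,1)$ at $Z=1$.

For $Z\ge1$ and $|V|<1$, the denominator in \eqref{ode} is at most $-2(Z-V)^2<0$. So $V$ continues analytically to all $Z>1$, with $|V|<1$. The factors $Z-V$ and $1-ZV$ never vanish together. Hence \eqref{Th} defines an even analytic function $\Theta>0$.

{\it Step 6. The weight $\varphi$.} With $g=-\varphi'/\varphi$, condition \eqref{repel} reads $\partial_Z\ell_\sigma+g\ell_\sigma>0$. It is open and convex in $g$. By a partition of unity, it suffices to find one admissible number $g$ at each $Z$, with $g=0$ at $Z=0$. Write $\ell_\pm$ for $\sigma=\pm1/\sqrt3$.

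At $Z=0$ we have $\partial_Z\ell_\sigma=1-\beta(1-\sigma^2)>0$. For $0<Z<1$, with $\sigma=\tanh\theta_\sigma$,
\[
\ell_\sigma=\frac{\sinh(X+\theta_\sigma)}{\cosh\zeta\,\cosh(\vartheta-\theta_\sigma)},\qquad\theta_\pm=\pm X_1 .
\]
For $Z>Z_1$ all the $\ell_\sigma$ are positive. This follows from the formula if $Z<1$, and from $|V|<1$ if $Z\ge1$. At $Z_1$ we have $\ell_-=0<\partial_Z\ell_-$ and $\ell_0,\ell_+>0$. In both cases a large $g$ is admissible.

For $0<Z<Z_1$ we have $\ell_-<0<\ell_0<\ell_+$. An admissible $g$ exists if $\ell_\sigma/|\ell_-|$ has positive derivative for $\sigma=0$ and $\sigma=1/\sqrt3$. Its logarithmic derivative in $\zeta$ is
\[
X'\big[\coth(X+\theta_\sigma)+\coth(X_1-X)\big]+\vartheta'\big[\tanh(\vartheta+X_1)-\tanh(\vartheta-\theta_\sigma)\big].
\]
This is positive, because $X'>0$ and $\vartheta'=1-X'>0$ by Step 1. The proof of Proposition \ref{profile} is complete. \qed

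\end{document}
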